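\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{Defi}{Definition}[section]
\newtheorem{Rema}[Defi]{Remark}
\theoremstyle{plain}
\newtheorem{Theo}[Defi]{Theorem}
\newtheorem{Prop}[Defi]{Proposition}
\newtheorem{Coro}[Defi]{Corollary}
\newtheorem{Lemm}[Defi]{Lemma}
\newtheorem{DefiLemm}[Defi]{Definition and Lemma}
\numberwithin{equation}{section}
\renewcommand{\proofname}{\textbf{Proof}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Fl}{\mathbb{F}_\ell}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\RR}{\mathrm{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\sign}{\operatorname{sign}}

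\begin{document}

\title{Projective threefolds with a given homotopy type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper shows that one homotopy type can contain infinitely many pairwise non-homeomorphic smooth complex projective threefolds. Hence the Pontryagin classes cannot be dropped from Sullivan's finiteness theorem for simply connected K\"ahler manifolds, even in the lowest dimension it covers. The examples are families of curves over Halphen surfaces. They can be chosen rationally connected, or minimal and spin of Kodaira dimension one or two. Those of Kodaira dimension one have the homotopy type of a Calabi-Yau threefold.

We also prove that there is no such family of simply connected uniruled spin threefolds. Among simply connected spin threefolds, this leaves only Kodaira dimension zero undecided.
\end{abstract}

\section{Introduction}
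A simply connected smooth projective surface is determined up to homeomorphism by its homotopy type \cite{Freedman}. In higher dimensions, the basic result is due to Sullivan \cite[Theorem 12.5]{Sullivan}: the integral cohomology ring and the rational Pontryagin classes of a simply connected compact K\"ahler manifold of dimension at least three leave only finitely many possibilities for the underlying smooth manifold. For general smooth manifolds, the Pontryagin classes vary almost freely within a homotopy type. For example, infinitely many different $6$-manifolds are homotopy equivalent to $\PP^3$. Only one of them is K\"ahler, however \cite{LW90}. One is led to ask whether the Pontryagin classes are needed in Sullivan's theorem: does a homotopy type contain only finitely many projective manifolds, up to homeomorphism? Our purpose is to answer this question, in the negative, for threefolds.

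Several results show that the K\"ahler condition severely restricts the first Pontryagin class. Koll\'ar proved that K\"ahler manifolds with $b_2 = 1$, given cohomology ring and given Pontryagin classes form a bounded family \cite[Theorem 4.2.3]{Kollar}. The work closest to ours is that of Schreieder and Tasin \cite{ST19}. They showed that spin threefolds of general type with bounded Betti numbers have finitely many deformation types, which gives a positive answer for this class. They also showed that the homotopy type of a simply connected spin K\"ahler threefold with $\HH^3 = 0$ contains infinitely many manifolds that are \emph{not} K\"ahler. In the other direction, Libgober and Wood found complete intersections that are homotopy equivalent but not homeomorphic \cite{LW82}. A homotopy type contains only finitely many families of complete intersections, though. Friedman and Morgan \cite{FM88}, and later Schreieder and Tasin \cite{ST16}, used multiple fibers of elliptic surfaces to put infinitely many algebraic structures on one manifold. There, the divisibility of the canonical class varies and the Pontryagin classes stay fixed. We know of no infinite family of homotopy equivalent, non-homeomorphic projective threefolds in the literature.

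We borrow the use of multiple fibers from these last two papers, but apply it to a discriminant instead of the canonical class. Consider a family of curves over a surface $S$, with discriminant curve $\Delta$. The first Pontryagin class of the total space involves $\Delta$, because singular fibers contribute to signatures. The cohomology ring need not involve $\Delta$, provided that the family adds just one class to $\HH^2(S)$. To profit from this, the class of $\Delta$ has to go to infinity while the Betti numbers stay fixed. Halphen surfaces achieve that: their smooth fibers are elliptic curves whose classes are arbitrarily divisible.

In more detail, for $g, k \geq 1$ we take a Halphen surface $S$ of index $m = (4g+2)k$. It has sections $s$ of $-K_S$ and $f$ of $-mK_S$ without common zeros. We let $X_{g,k} \to S$ be the family of genus $g$ curves
$$y^2 = x^{2g+1} + \varepsilon s^{4gk} x + f$$
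(Definition and Lemma \ref{X}). The threefold $X_{g,k}$ is simply connected, its homology is torsion-free, and its second cohomology is generated by $\HH^2(S, \Z)$ and the section at infinity (Proposition \ref{cohomology}). For odd $k$, its cubic form does not depend on $k$, whereas
$$p_1(X_{g,k}) \cdot D = 12 g (g+1) k \, (K_S \cdot D), \qquad D \in \HH^2(S, \Z).$$
We conclude that \emph{for fixed $g$ and odd $k$, the threefolds $X_{g,k}$ are homotopy equivalent and pairwise non-homeomorphic} (Theorem \ref{main}). They are minimal and spin, and $X_{1,1}$ is a Calabi-Yau threefold. Conic bundles over the same surfaces give \emph{rationally connected} examples (Theorem \ref{conic}). These are not spin, and we show that this is unavoidable (Theorem \ref{finite}).

We do not decide the question for Calabi-Yau threefolds among themselves. Also, the Chern numbers are constant in each of our families, so the examples have no bearing on Kotschick's boundedness problem for $c_1^3$ \cite{Kotschick}.

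\section{Preliminaries} \label{prelim}
This section provides the two ingredients shared by Sections \ref{hyper} and \ref{uniruled}. We first recall how to compare simply connected $6$-manifolds, and then construct the base surfaces.

All varieties are complex, and a \emph{threefold} is smooth, connected and projective. Line bundles are written additively and are not distinguished from their first Chern classes. Pullbacks are usually omitted from the notation. We write $e$ for the topological Euler characteristic.

\subsection{Six-manifolds}
Let $X$ be a closed, oriented, simply connected smooth $6$-manifold with torsion-free homology. The lattice $\HH^2(X, \Z)$ carries the cubic form $x \mapsto x^3$ and the linear form $x \mapsto p_1(X) \cdot x$. Together with $b_3(X)$ and $w_2(X)$, these determine $X$ \cite{Wall, Jupp}. We need the following part of Zhubr's homotopy classification.

\begin{Theo} \label{zhubr}
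\textup{(\cite{Zhubr}, see \cite[Theorem 2]{OV})}
Let $X$ and $X'$ be as above, with $b_3(X) = b_3(X')$. Suppose there is an isomorphism $\HH^2(X, \Z) \cong \HH^2(X', \Z)$ preserving the cubic form, the class $w_2$, and the linear form $p_1$ modulo $48$. Then there is an orientation-preserving homotopy equivalence $X \to X'$.
\end{Theo}

\begin{DefiLemm} \label{invariant}
Suppose that the cubic form of $X$ is the product of a non-zero linear form and a quadratic form of rank at least three. Let $W \subset \HH^2(X, \Z)$ be the kernel of the linear form. We define $d(X) \geq 0$ by
$$p_1(X) \cdot W = d(X) \Z.$$
This number is a homeomorphism invariant.
\end{DefiLemm}

\begin{proof}
The quadratic form is irreducible, so $W \otimes \Q$ is the only hyperplane on which the cubic form vanishes. A homeomorphism preserves the cubic form up to sign, hence it preserves $W$. It also preserves the rational class $p_1$ \cite{Novikov}.
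\end{proof}

For a threefold $X$, the class $w_2(X)$ is the reduction of $K_X$ modulo $2$. Moreover $p_1 = c_1^2 - 2c_2$, so the Riemann-Roch theorem gives
\begin{equation} \label{RR}
p_1(X) \cdot K_X = K_X^3 + 48 \chi(\cO_X).
\end{equation}

\subsection{Halphen surfaces}
Blow up $\PP^2$ nine times, each time in a point on the strict transform of a fixed smooth cubic. Let $S$ be the resulting surface and $C \subset S$ the strict transform of the cubic. The usual basis identifies $\HH^2(S, \Z) = \Pic(S)$ with a fixed unimodular lattice $\Lambda$ of signature $(1,9)$, and the class
$$G := [C] = -K_S$$
with a fixed primitive vector satisfying $G^2 = 0$. We have $e(S) = 12$ and $p_1(S) = -24$. The surface $S$ is called a \emph{Halphen surface of index $m$} if $\tau := \cO_C(C) \in \Pic^0(C)$ has order exactly $m$. We write $s$ for a section of $\cO_S(C)$ with divisor $C$.

The first part of the next lemma is classical. The second part is only used in Section \ref{uniruled}.

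\begin{Lemm} \label{halphen}
\begin{enumerate}[(i)]
\item \label{pencil}
On a Halphen surface $S$ of index $m$, there is a section $f$ of $mG$ without zeros on $C$. The morphism $t := f/s^m : S \to \PP^1$ has connected fibers, and its smooth fibers have genus one. Every fiber other than $t^{-1}(\infty) = mC$ has a component of multiplicity one.
\item \label{four}
For any $m \geq 1$, there is a Halphen surface $S$ of index $m$ with the following property. It contains disjoint smooth rational curves $R_1, \dots, R_4$ with $R_i^2 = -2$ which do not meet $C$, and $R_1 + \dots + R_4 = 2N$ for a line bundle $N$ that is non-trivial on the general fiber of $t$.
\end{enumerate}
\end{Lemm}

\begin{proof}
(\ref{pencil}): the bundle $j\tau$ has no cohomology unless $m$ divides $j$. The sequences
$$0 \to \cO_S((j-1)C) \to \cO_S(jC) \to j\tau \to 0$$
therefore show that $h^0(S, jG) = 1$ and $h^1(S, jG) = 0$ for $0 \leq j < m$, and that a trivialization of $m\tau$ extends to a section $f$. The sheaf $\cO_{mC}$ has a filtration with quotients $-j\tau$, $0 \leq j < m$, so $h^0(\cO_{mC}) = 1$. By semicontinuity the general fiber of $t$ is connected, hence all fibers are. As $K_S = -G$ has degree zero on all components of all fibers, $t$ is a relatively minimal fibration of genus one.

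Suppose that a fiber other than $mC$ is of the form $rF$ with $r > 1$. Since $G$ is primitive, $r$ divides $m$ and $F \in |(m/r)G|$. This contradicts $h^0(S, (m/r)G) = 1$. Finally, every non-multiple fiber in Kodaira's list has a component of multiplicity one \cite[V.7]{BHPV}.

(\ref{four}): take a general point $z$ on a smooth cubic and two lines through $z$ that are tangent to the cubic at points $z_1$ and $z_2$, respectively, different from $z$. Blow up $z$, $z_1$, $z_2$, and then the two points of the strict transform of the cubic lying above $z_1$ and $z_2$. Let $e_0, e_1, e_2, e'_1, e'_2$ be the total transforms of the exceptional curves, and $h$ the class of a line. For $i = 1, 2$, the classes
$$h - e_0 - e_i - e'_i, \qquad e_i - e'_i$$
are represented by smooth rational $(-2)$-curves. Their intersection numbers show that these four curves are disjoint from each other and from $C$. Their sum is $2N$ with $N := h - e_0 - e'_1 - e'_2$, and $N|_C = \cO_C(z_1 - z_2)$ is non-trivial.

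The $m$-torsion of $\Pic^0(C)$ is $(\Z/m)^2$, so there is an element $\tau$ of order $m$ such that $N|_C$ is not a multiple of $\tau$. At this stage the normal bundle $\nu$ of $C$ has degree four. Blowing up the points of a reduced divisor in $|\nu - \tau|$ gives a Halphen surface $S$ with $\cO_C(C) = \tau$. The restriction of $N$ to $mC$ has a filtration whose quotients $N|_C - j\tau$ are non-trivial of degree zero, so it has no sections. By semicontinuity, the restriction of $N$ to the general fiber has none either.
\end{proof}

\section{The hyperelliptic fibrations} \label{hyper}
Let $g, k \geq 1$, and let $S$ be a Halphen surface of index $m := (4g+2)k$. In this section, we construct a family of curves of genus $g$ over $S$ and compute the invariants of its total space. Away from $C$, the family is a fiber product of two pencils, as in the work of Schoen \cite{Schoen}. The multiplicity of $C$ allows us to extend it by smooth curves.

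\subsection{Definition}
Adding a multiple of $s^m$ to $f$, we may assume that an open disc $\DD \subset \CC$ centered at $0$ consists of regular values of $t$. For $\varepsilon \neq 0$, the polynomial $x^{2g+1} + \varepsilon x + c$ has a multiple root for exactly $2g$ values $c = c_1, \dots, c_{2g}$, and then it has one double root and otherwise simple roots. We fix $\varepsilon$ so small that all $c_i$ lie in $\DD$. We put
$$L := kG, \qquad \Delta := t^{-1}(\{c_1, \dots, c_{2g}\}).$$
Thus $\Delta$ is a disjoint union of smooth curves of genus one.

Let $Z \to S$ be the $\PP^1$-bundle whose fiber coordinates $x_0$ and $x_1$ are sections of $\xi$ and $\xi + 2L$, respectively, where $\xi$ is the relative hyperplane class. Put $A := (g+1)\xi + (2g+1)L$.

\begin{DefiLemm} \label{X}
We define $X = X_{g,k}$ to be the double cover of $Z$ obtained by taking the square root of
\begin{equation} \label{branch}
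x_0 \left( x_1^{2g+1} + \varepsilon s^{4gk} x_0^{2g} x_1 + f x_0^{2g+1} \right) \in \HH^0(Z, 2A).
\end{equation}
This is a smooth projective threefold. The projection $\pi : X \to S$ has smooth fibers of genus $g$ over $S \setminus \Delta$ and irreducible fibers with one node over $\Delta$. The reduced preimage $\sigma$ of $\{x_0 = 0\}$ is a section of $\pi$.
\end{DefiLemm}

\begin{proof}
Let $q : Y \to \CC$ be the family of complete curves $y^2 = x^{2g+1} + \varepsilon x + c$, where $c$ is the coordinate on $\CC$, realized as a double cover of $\CC \times \PP^1$. The map $q$ is smooth along its section at infinity. The complement of this section is the plane $\CC^2$ with coordinates $x, y$. In particular, $Y$ is smooth.

Over $S^\circ := S \setminus C$, the section $s^k$ trivializes $L$, and this gives
\begin{equation} \label{product}
\pi^{-1}(S^\circ) = S^\circ \times_{t, \CC, q} Y.
\end{equation}
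Over a point of $C$, the form \eqref{branch} becomes $x_0(x_1^{2g+1} + f x_0^{2g+1})$ with $f \neq 0$, which has simple roots. This proves the assertions on the fibers and on $\sigma$, and the smoothness of $X$ over $S \setminus \Delta$. Near $\Delta$ the map $t$ is smooth, so by \eqref{product} $X$ is smooth over $Y$ there.
\end{proof}

\subsection{Cohomology}
The pencil $q$ was chosen because its total space is essentially the affine plane. We use this through the following lemma. Let $\ell$ be any prime and $\cF := \RR^1 q_* \Fl$.

\begin{Lemm} \label{acyclic}
The space $Y_\DD := q^{-1}(\DD)$ is simply connected. Moreover, $\HH^0(\DD, \cF) = 0$ and $\HH^1(\CC, \cF) = 0$.
\end{Lemm}

\begin{proof}
The manifold $Y$ is simply connected, since the complement of a divisor in $Y$ is $\CC^2$. The map $q$ is a fiber bundle away from the points $c_i \in \DD$, so $Y_\DD \subset Y$ is a homotopy equivalence. By the Gysin sequence, $\HH^2(Y, \Fl)$ is spanned by the class of the section at infinity, which is non-zero on each fiber.

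The constant sheaf $q_* \Fl$ has no higher cohomology on $\DD$ or on $\CC$. Hence the Leray spectral sequence identifies $\HH^0(\DD, \cF)$ with $\HH^1(Y_\DD, \Fl) = 0$, and $\HH^1(\CC, \cF)$ with the kernel of $\HH^2(Y, \Fl) \to \HH^0(\CC, \RR^2 q_* \Fl)$, which is zero.
\end{proof}

\begin{Prop} \label{cohomology}
\begin{enumerate}[(i)]
\item \label{pi1} The threefold $X$ is simply connected.
\item \label{H2} Its homology is torsion-free, and $\HH^2(X, \Z) = \Lambda \oplus \Z\sigma$.
\item \label{b3} We have $b_3(X) = 24g$.
\end{enumerate}
\end{Prop}

\begin{proof}
(\ref{pi1}): let $U := S \setminus \Delta$. The group $\pi_1(\pi^{-1}(U))$ surjects onto $\pi_1(X)$. Since $\pi$ is a fiber bundle with a section over $U$, this group is generated by the fundamental groups of the section and of any one fiber. The former maps trivially to $\pi_1(X)$, because $\sigma \cong S$ is simply connected. For the latter, choose a continuous section of $t$ over $\DD$. By \eqref{product}, it yields a continuous map $Y_\DD \to X$ sending fibers of $q$ homeomorphically to fibers of $\pi$. So we are done by Lemma \ref{acyclic}.

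(\ref{H2}): let $\cH := \RR^1 \pi_* \Fl$. We claim that
\begin{equation} \label{vanishing}
\HH^1(S, \cH) = 0.
\end{equation}
The sheaf $\cH$ is locally constant near $C$, which has real codimension two, so $\HH^1(S, \cH)$ injects into $\HH^1(S^\circ, \cH)$. By \eqref{product} and proper base change, $\cH|_{S^\circ} = t^* \cF$. The map $t : S^\circ \to \CC$ is proper with connected fibers, so its Leray spectral sequence gives an exact sequence
$$\HH^1(\CC, \cF) \to \HH^1(S^\circ, \cH) \to \HH^0(\CC, \RR^1 t_* \Fl \otimes \cF).$$
The group on the left is zero by Lemma \ref{acyclic}.

Let $\alpha$ be an element of the group on the right. As $\RR^1 t_* \Fl$ is constant on $\DD$, the same lemma shows $\alpha|_\DD = 0$. Both tensor factors are locally constant outside a finite set, so $\alpha$ is supported at the critical values of $t$. Let $c$ be such a value, $B$ a small disc around $c$, and $F \subset t^{-1}(B)$ a smooth fiber. The sheaf $\cF$ is constant on $B$, and the stalk of $\RR^1 t_* \Fl$ at $c$ is $\Hom(\pi_1(t^{-1}(B)), \Fl)$. To get $\alpha = 0$, it is therefore enough to see that $\pi_1(F) \to \pi_1(t^{-1}(B))$ is onto. The target is a quotient of $\pi_1(t^{-1}(B \setminus \{c\}))$, which is generated by $\pi_1(F)$ and any lift of a simple loop around $c$. By Lemma \ref{halphen}(\ref{pencil}), $t$ has a local section at $c$, so this lift can be chosen contractible in $t^{-1}(B)$. This proves \eqref{vanishing}.

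All fibers of $\pi$ are irreducible, so $\pi_* \Fl$ and $\RR^2 \pi_* \Fl$ are constant of rank one, the latter being trivialized by $\sigma$. The Leray spectral sequence for $\pi$ and \eqref{vanishing} now give
$$\dim \Hom(\HH_2(X, \Z), \Fl) = \dim \HH^2(X, \Fl) \leq b_2(S) + 1 = 11$$
for all $\ell$. On the other hand, $\Lambda \oplus \Z\sigma \to \HH^2(X, \Z)$ is split injective, as one sees by restricting to a fiber and to $\sigma$. Hence this map is an isomorphism and $\HH_2(X, \Z)$ is free. By (\ref{pi1}) and Poincar\'e duality, the other homology groups are free as well.

(\ref{b3}): a node raises the Euler characteristic of a fiber by one. Thus
$$e(X) = (2 - 2g) e(S) + e(\Delta) = 24 - 24g,$$
while $e(X) = 24 - b_3(X)$ by (\ref{pi1}) and (\ref{H2}).
\end{proof}

\subsection{Characteristic classes and the homotopy type}

\begin{Lemm} \label{classes}
The following identities hold in $\HH^*(X, \Z)$:
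\begin{align}
\sigma^2 &= -k G \sigma, \label{sigma} \\
K_X &= (2g-2)(\sigma + kG) + (k-1)G, \label{canonical} \\
p_1(X) &= p_1(S) - 12 g (g+1) k \, G \sigma. \label{pontryagin}
\end{align}
Moreover, $K_X$ is semiample.
\end{Lemm}

\begin{proof}
On $X$ we have $\xi = 2\sigma$. As $x_0$ and $x_1$ have no common zero, $\xi(\xi + 2L) = 0$. Since the cohomology is torsion-free, this gives \eqref{sigma}.

The threefold $X$ is the zero locus of a section of $2A$ on the total space of the line bundle $A$ over $Z$. Together with the Euler sequence for $Z \to S$, this gives
$$c(X) = c(S) \, \frac{(1 + \xi)(1 + \xi + 2L)(1 + A)}{1 + 2A}.$$
Hence $K_X = -G - 2\xi - 2L + A$, which is \eqref{canonical}, and
$$p_1(X) = p_1(S) + \xi^2 + (\xi + 2L)^2 - 3A^2.$$
From $L^2 = 0$ and $\xi^2 = -2L\xi$ we get $\xi^2 + (\xi + 2L)^2 = 0$ and
$$A^2 = \left( -2(g+1)^2 + 2(g+1)(2g+1) \right) L\xi = 4g(g+1) L\sigma.$$
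This proves \eqref{pontryagin}.

The sections $s^m$ and $f$ generate $mG$. The sections $x_1^{2g+1}$, $s^m x_0^{2g+1}$ and $f x_0^{2g+1}$ generate $(2g+1)(\xi + 2L)$. So $G$ and $\sigma + kG$ are semiample. Since $\Pic(X)$ injects into $\HH^2(X, \Z)$, \eqref{canonical} shows that $K_X$ is semiample too.
\end{proof}

We can now prove the main result.

\begin{Theo} \label{main}
Fix $g \geq 1$ and let $k$ run through the odd positive integers.
\begin{enumerate}[(i)]
\item \label{m1} The threefolds $X_{g,k}$ are simply connected and spin, and they all have the same oriented homotopy type.
\item \label{m2} No two of them are homeomorphic.
\item \label{m3} They are minimal. The canonical bundle of $X_{1,1}$ is trivial. The Kodaira dimension of $X_{g,k}$ is one if $g = 1$ and $k > 1$, and two if $g \geq 2$.
\item \label{m4} Their Chern numbers and Hodge numbers do not depend on $k$.
\end{enumerate}
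\end{Theo}

\begin{proof}
(\ref{m1}): by \eqref{canonical}, $K_X$ is divisible by two, so $w_2(X) = 0$. Put
$$\eta := \sigma + \tfrac{k-1}{2} G.$$
Then $\HH^2(X, \Z) = \Lambda \oplus \Z\eta$ by Proposition \ref{cohomology}. From \eqref{sigma} and $G^2 = 0$ we obtain $\eta^2 = -G\eta$ and $\eta^3 = 0$. Therefore, for $a \in \Z$ and $D \in \Lambda$,
\begin{align}
(a\eta + D)^3 &= 3a \left( D^2 - a \, (G \cdot D) \right), \label{cubic} \\
p_1(X) \cdot (a\eta + D) &= -24a - 12g(g+1)k \, (G \cdot D). \label{linear}
\end{align}
The products on the right are taken in $\Lambda$, and \eqref{linear} follows from \eqref{pontryagin}. The form \eqref{cubic} does not involve $k$. Neither does \eqref{linear} modulo $48$, because $12g(g+1)$ is a multiple of $24$ and $k$ is odd. Since $b_3(X) = 24g$, Theorem \ref{zhubr} applies.

(\ref{m2}): by \eqref{cubic}, the invariant $d(X)$ of \ref{invariant} is defined, with $W = \Lambda$. The vector $G$ is primitive and $\Lambda$ is unimodular, so \eqref{linear} gives
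$$d(X_{g,k}) = 12g(g+1)k.$$

(\ref{m3}): as $K_X$ is semiample, it is nef, and the Kodaira dimension is the largest $i$ such that $K_X^i \neq 0$ in rational cohomology. For $g = 1$ we have $K_X = (k-1)G$. In general, \eqref{sigma} and \eqref{canonical} give $K_X^3 = 0$ and
$$K_X^2 = 4(g-1)(gk-1) \, G\sigma,$$
which is non-zero for $g \geq 2$.

(\ref{m4}): we have seen that $c_1^3 = 0$ and $c_3 = 24(1-g)$. By \eqref{linear}, $p_1(X) \cdot K_X = 48(1-g)$, so \eqref{RR} gives $\chi(\cO_X) = 1-g$, that is, $c_1 c_2 = 24(1-g)$. Since $\HH^2(X, \Z)$ is generated by divisors, $h^{2,0} = 0$ and $h^{1,1} = 11$. It follows that $h^{3,0} = g$ and $h^{2,1} = 11g$.
\end{proof}

\section{Uniruled threefolds} \label{uniruled}
We now turn to negative Kodaira dimension. Singular conics are reducible, so a conic bundle adds just one class to $\HH^2(S)$ only if monodromy along the discriminant exchanges the two lines. We arrange this in Section \ref{conicsection}, and treat spin threefolds in Section \ref{spinsection}.

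\subsection{Conic bundles} \label{conicsection}
Recall that a conic bundle $V \to S$ with smooth total space is \emph{standard} if the preimage of every irreducible curve is irreducible. If $S$ is rational and the discriminant curve of a standard conic bundle is connected, then $\HH^3(V, \Z)$ is torsion-free. This goes back to Artin and Mumford \cite{AM}, see \cite[(6.3.1)]{Prokhorov}. Conic bundles with $\HH^3(V, \Z) = 0$ and large discriminant were used by Sarkisov as examples of irrational varieties \cite{Sarkisov, Prokhorov}. We need an explicit construction in order to control the cubic form.

Let $j \geq 1$, and let $S$ be a surface of index $m := 16j$ as in Lemma \ref{halphen}(\ref{four}). Let $\rho$ be a section of $2N$ with divisor $R_1 + \dots + R_4$. The curves $R_i$ lie in fibers of $t$. So we can choose $f$ such that $\Delta := \{f = 0\}$ is a smooth fiber, disjoint from the $R_i$, on which $N$ is non-trivial. We put $M := 8jG$ and note that
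\begin{equation} \label{numbers}
M^2 = M \cdot N = M \cdot R_i = 0, \qquad N^2 = -2, \qquad N \cdot R_i = -1.
\end{equation}
Consider the $\PP^2$-bundle over $S$ with relative hyperplane class $\zeta$ whose fiber coordinates $u$, $v$, $w$ are sections of $\zeta$, $\zeta - N$, $\zeta - M$. Let $\tilde V$ be the hypersurface
$$u^2 = \rho v^2 + f w^2.$$

\begin{DefiLemm} \label{V}
The threefold $\tilde V$ is smooth. The preimage of $R_i$ has two components $E_i$ and $E'_i$, and the $E_i$ can be blown down. We denote the result by $V = V_j$. It is a standard conic bundle over $S$ with discriminant $\Delta$.
\end{DefiLemm}

\begin{proof}
The divisor of $\rho f$ is smooth, so $\tilde V$ is smooth. On $R_i$ we have $f = \gamma_i^2 s^m$ for a constant $\gamma_i \neq 0$, and $s$ has no zeros there. Thus the preimage of $R_i$ consists of the two $\PP^1$-bundles $u = \pm \gamma_i s^{8j} w$. They meet transversally along $w = 0$, so
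\begin{equation} \label{normal}
E_i|_{E_i} = (R_i - E'_i)|_{E_i} = (R_i - \zeta + M)|_{E_i}.
\end{equation}
This has degree $-1$ on the rulings of $E_i$. By \cite{FN}, these rulings can be contracted, which gives a compact complex manifold $V$ over $S$. The fibers of $V$ over $R_i$ are smooth rational curves. The bundle $-K_V$ has positive degree on every component of every fiber, so $V$ is projective.

Over $\Delta$, the two lines of a fiber are $u = \pm \sqrt{\rho} \, v$. A square root of $\rho|_\Delta$ would trivialize $N|_\Delta$. Hence the lines are parametrized by a connected double cover of $\Delta$, and $V$ is standard.
\end{proof}

\begin{Prop} \label{conicinvariants}
Let $\omega := K_V - K_S$.
\begin{enumerate}[(i)]
\item \label{c1} The threefold $V$ is rationally connected and simply connected. Its homology is torsion-free, $\HH^3(V, \Z) = 0$, and $\HH^2(V, \Z) = \Lambda \oplus \Z\omega$.
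\item \label{c2} For $D \in \Lambda$ we have
$$\omega D^2 = -2D^2, \quad \omega^2 D = -\Delta \cdot D, \quad \omega^3 = 4, \quad p_1(V) \cdot D = -3\Delta \cdot D.$$
\end{enumerate}
\end{Prop}

\begin{proof}
(\ref{c1}): $V$ is rationally connected by \cite{GHS}. Hence it is simply connected and $\HH^2(V, \Z) = \Pic(V)$. The two lines in a singular fiber are algebraically equivalent, so every divisor has even degree on the fibers. The class $\omega$ has degree $-2$. A divisor of degree zero is trivial on the generic fiber, and so comes from $S$, because $V$ is standard. This determines $\HH^2(V, \Z)$. Next, $e(V) = 2e(S) + e(\Delta) = 24$ forces $b_3(V) = 0$. As $\Delta$ is connected, $\HH^3(V, \Z)$ is torsion-free, hence zero. By universal coefficients and Poincar\'e duality, the homology is torsion-free.

(\ref{c2}): the first formula holds since $\omega$ has degree $-2$ on the fibers. For the second and the fourth, we may assume that $D$ is a smooth curve transverse to $\Delta$. Its preimage $V_D$ is a $\PP^1$-bundle over $D$ blown up in $\Delta \cdot D$ points. So the square of its relative canonical class and its signature both equal $-\Delta \cdot D$. The normal bundle of $V_D$ has square zero, whence $p_1(V) \cdot D = 3 \sign(V_D)$.

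It remains to compute $\omega^3$. By adjunction, the relative canonical class of $\tilde V$ is $\tilde\omega = M + N - \zeta$. The coordinates $v$ and $w$ have no common zero on $\tilde V$, so $(\tilde\omega - M)(\tilde\omega - N) = 0$, that is, $\tilde\omega^2 = (M + N)\tilde\omega$. Using \eqref{numbers} we find
$$\tilde\omega^3 = -2(M+N)^2 = 4, \qquad \tilde\omega^2 E_i = -(M+N) \cdot R_i = 1.$$
By \eqref{normal}, $E_i|_{E_i}$ is the restriction of $\tilde\omega + R_i - N$, and $(R_i - N) \cdot R_i = -1$. Hence $\tilde\omega E_i^2 = 2$ and $E_i^3 = 3$. The pullback of $\omega$ to $\tilde V$ is $\tilde\omega - \sum_i E_i$, so
$$\omega^3 = 4 + 4(-3 + 6 - 3) = 4. \qedhere$$
\end{proof}

\begin{Theo} \label{conic}
The rationally connected threefolds $V_j$, $j \geq 1$, all have the same oriented homotopy type, and no two of them are homeomorphic.
\end{Theo}

\begin{proof}
Put $\eta := \omega - 4jG$, so that $\HH^2(V, \Z) = \Lambda \oplus \Z\eta$. Since $\Delta = 16jG$, Proposition \ref{conicinvariants} gives $\eta^2 D = 0$ for $D \in \Lambda$, and $\eta^3 = 4$. Further,
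$$K_V = \eta + (4j-1)G.$$
So $w_2(V)$ is the reduction of $\eta + G$, and $K_V^3 = 4$. By \eqref{RR}, $p_1(V) \cdot K_V = 52$. As $p_1(V) \cdot G = 0$, we arrive at
\begin{align*}
(a\eta + D)^3 &= 2a \left( 2a^2 - 3D^2 \right), \\
p_1(V) \cdot (a\eta + D) &= 52a - 48j \, (G \cdot D).
\end{align*}
The first assertion now follows from Theorem \ref{zhubr}. The second follows from \ref{invariant}, since $d(V_j) = 48j$.
\end{proof}

\subsection{The spin case} \label{spinsection}
A line in a singular conic has canonical degree $-1$, so it cannot occur on a spin threefold. More generally, Schreieder and Tasin observed that the minimal model program is very restricted for spin threefolds \cite[Section 3]{ST19}. Any such threefold of negative Kodaira dimension arises by successive blow-ups of points from a smooth threefold of one of the following kinds: a Fano threefold, a smooth $\PP^1$-fibration over a surface, or a quadric bundle of relative Picard number one over a curve.

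\begin{Theo} \label{finite}
Up to homeomorphism, there are only finitely many simply connected spin threefolds of negative Kodaira dimension with a given integral cohomology ring.
\end{Theo}

\begin{proof}
Let $X \to X_0$ be a sequence of blow-ups as above. Its length is less than $b_2(X)$. Fano threefolds form finitely many families, so we may assume that $X_0$ is of one of the other two kinds. By Sullivan's theorem, quoted in the introduction, it suffices to show that the cohomology ring and an orientation leave finitely many possibilities for the linear form $p_1(X)$.

The total transforms $E_1, \dots, E_r$ of the exceptional divisors satisfy
$$p_1(X) = p_1(X_0) + 4 \textstyle\sum_i E_i^2,$$
and $\HH^2(X_0, \Z)$ is their common annihilator in $\HH^2(X, \Z)$. Each of them is a class $E$ with $E^3 = 1$ such that $Exy = \lambda(x)\lambda(y)$ for some linear form $\lambda$. Let $E'$, $\lambda'$ be a second pair with this property. Then $\lambda(E')\lambda = \lambda'(E)\lambda'$. If $\lambda$ and $\lambda'$ are proportional, then so are $E$ and $E'$ by the hard Lefschetz theorem, and thus $E = E'$. Otherwise $\lambda(E') = 0$. So the classes with this property are linearly independent, and in particular finite in number. This reduces us to the case $X = X_0$.

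Suppose that $X \to T$ is a smooth $\PP^1$-fibration, with relative canonical class $\omega$. The cubic form vanishes on the hyperplane $W := \HH^2(T, \Q)$, so there are at most three possibilities for $W$. The degree on fibers is an integral linear form $\delta$ that vanishes on $W$ and takes the value $-2$. So there are finitely many possibilities for $\delta$. The class $\omega$ satisfies $\delta(\omega) = -2$ and $\omega^2 W = 0$. It is the only rational class that does, because $(\omega + D)^2 D' = -4 D \cdot D'$ for $D, D' \in W$. Finally,
$$p_1(X) \cdot x = \omega^2 x + 3 \sign(T) \delta(x),$$
and $|\sign(T)| < b_2(X)$.

Suppose that $X$ is a quadric bundle. Its base is $\PP^1$, $b_2(X) = 2$, and $X$ is a divisor in a $\PP^3$-bundle \cite[Theorem 3.5]{Mori}. Let $\phi$ be the class of a fiber. Write $[X] = 2\zeta + b\phi$, where $\zeta$ is the rational relative hyperplane class with $\zeta^4 = 0$. Then
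$$c(X) = \frac{(1 + \zeta)^4 (1 + 2\phi)}{1 + 2\zeta + b\phi},$$
which gives $K_X^3 = 16b - 48$ and $e(X) = 8 - 4b$. Hence $p_1(X) \cdot K_X = 32 - 4e(X)$ by \eqref{RR}. A smooth quadric has signature zero, so $p_1(X) \cdot \phi = 0$. As $K_X \notin \Q\phi$, the form $p_1(X)$ is a primitive linear form vanishing on $\phi$, multiplied by an integer of absolute value at most $|32 - 4e(X)|$. Since $\phi^3 = 0$, there are at most three possibilities for the line $\Q\phi$.
\end{proof}

\begin{Coro}
Consider simply connected spin threefolds of Kodaira dimension $\kappa$. The number of their homeomorphism types within one homotopy type is always finite for $\kappa = -\infty$ and $\kappa = 3$. It can be infinite for $\kappa = 1$ and $\kappa = 2$.
\end{Coro}

\begin{proof}
The case $\kappa = 3$ is due to Schreieder and Tasin \cite[Theorem 2]{ST19}. The other cases are Theorems \ref{finite} and \ref{main}.
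\end{proof}

\begin{Rema}
By \cite[Section 3]{ST19}, a simply connected spin threefold with $\kappa = 0$ is a Calabi-Yau threefold blown up in points. An infinite family in this remaining case would therefore produce infinitely many topological types of Calabi-Yau threefolds. Our construction does not reach it: by \eqref{canonical}, the integer $k$ that makes $p_1$ grow also makes the canonical class grow.
\end{Rema}

\end{document}
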